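\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Links}{\mathbf{Links}}
\newcommand{\CKh}{\mathit{CKh}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Coherent functoriality of Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Khovanov complex, and more generally the integral equivariant $\gl_N$ complex, is homotopy coherently functorial for oriented links in $S^3$. More strongly, these complexes form an algebra over the topological operad of lasagna diagrams, rotations included. The algebra is unique up to contractible choice once it is required to extend the usual state sum. This proves a conjecture of Manolescu, Walker and Wedrich.

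No list of higher movie moves is needed. The proof shows that a universal lasagna algebra has no homology of negative degree on planar webs, and then truncates it.
\end{abstract}

\maketitle

\section{Introduction}

Khovanov homology \cite{Kho} and its $\gl_N$ relatives \cite{KR} are computed from chain complexes, on which link cobordisms act by chain maps. Originally these maps were defined only up to sign \cite{Jac}. Clark, Morrison and Walker \cite{CMW} removed the ambiguity for $N=2$, and obtained a functor on oriented links in $B^3$ and isotopy classes of cobordisms; see also \cite{Cap,Bla}. Ehrig, Tubbenhauer and Wedrich \cite{ETW} did the same for all $N$. Morrison, Walker and Wedrich \cite{MWW,MWW3} extended the functor to $S^3$, and then to \emph{lasagna diagrams}, which are surfaces in a $4$-ball with smaller $4$-balls removed.

These theorems say that isotopic surfaces give homotopic chain maps. One would like an isotopy to give a particular homotopy, a two-parameter family to give a homotopy between homotopies, and so on, compatibly with gluing. Manolescu, Walker and Wedrich \cite{MWW2} conjectured that such a fully coherent theory exists for links in $S^3$, as the input for a chain-level invariant of $4$-manifolds. For links in $\R^3$, Wedrich \cite[Conjecture 4.1]{Wed} asks for an $E_3$-monoidal functor of $\infty$-categories. We prove both conjectures.

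Fix $N\ge2$ and let $R=\Z[e_1,\dots,e_N]$. Let $\cV$ be the derived $\infty$-category of $q$-graded $R$-modules. Write $\Links(M)$ for the $\infty$-category of oriented links in $M$, whose morphism spaces are the spaces of oriented cobordisms in $M\times I$.

\begin{thm}\label{thm:functor}
The equivariant $\gl_N$ complex extends to a functor of $\infty$-categories $\CKh\colon\Links(S^3)\to\cV$. Its restriction to $\Links(\R^3)$ is $E_3$-monoidal, and induces the functor of \cite{ETW} on homotopy categories.
\end{thm}

Base change gives the same result for the ordinary and the deformed theories. Taking $N=2$ and $e_1=e_2=0$ gives integral Khovanov homology in its sign-corrected form.

Theorem \ref{thm:functor} is part of a larger structure. Let $\cL$ be the coloured operad whose colours are oriented links in $S^3$ and whose operations form the \emph{spaces} of lasagna diagrams. Input balls may move and rotate freely.

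\begin{thm}\label{thm:lasagna}
The complexes $\CKh(L)$ form an algebra over $\cL$ in $\cV$.
\end{thm}

We should say which algebra is meant, since over a field one could always give the homology a zero differential. If a surface projects to $3$-space with only transverse double curves, it acts on cubes of resolutions by an explicit state sum. These surfaces form an operad $\cI\subset\cL$, and the cubes form a strict $\cI$-algebra $F$. Also, every surface $\Sigma$ in $B^4$ has its usual homology class $[\Sigma]$. Both constructions are recalled in \S\ref{sec:statesum}.

\begin{thm}\label{thm:unique}
Consider $\cL$-algebras $G$ equipped with an equivalence of $\cI$-algebras $F\simeq G$ under which each surface $\Sigma$ in $B^4$ represents $[\Sigma]$. The space of these is contractible.
\end{thm}

The closest earlier result is due to Liu, Mazel-Gee, Reutter, Stroppel and Wedrich \cite{LMRSW}, who made the braiding on complexes of Soergel bimodules coherent; see also \cite{SW}. It concerns braids rather than links and their cobordisms. We share with it the idea of controlling higher homotopies through the crossingless part of the theory, which has none.

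Our proof has two stages. First we keep a projection to $3$-space. Every singularity in a generic family of projections is bounded by an unlink, whose complex is concentrated in one degree. This extends to all orders the rigidity argument for movie moves of Bar-Natan \cite{BN} and Khovanov \cite{Kho2}, which is also used in \cite{CMW}. Then we freely adjoin the remaining lasagna operations, and show that on planar webs this changes the homology only in positive degrees.

Several other ideas are borrowed. Measuring degrees on planar webs is in the spirit of weight structures \cite{Bon}. Computing scalars in a Lee-type deformation follows \cite{Bla,ETW}, and changing crossings by means of Hopf links follows \cite{MWW3}. The cutting arguments are modelled on \cite{GRW}.

Section \ref{sec:construction} carries out the first stage and Section \ref{sec:four} the second. Section \ref{sec:remarks} records comparisons and consequences. Three technical lemmas are proved in the appendix.

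\section{The construction over a projection}\label{sec:construction}

Differentials lower degree. The $q$-grading carries no signs, and $q$-shifts are suppressed. Limits, colimits and coends are homotopical. An algebra over an operad of surfaces means an algebra in $\cV$ over its singular chains, where $\Sigma$ has $q$-degree $(1-N)\chi(\Sigma)$. Restriction along a map of operads preserves limits and sifted colimits, and has a left adjoint, called induction \cite[\S\S3.1--3.2]{HA}. We write $T_{\mathcal O}$ for the free $\mathcal O$-algebra functor.

\subsection{Operads of surfaces}

Our model $4$-ball is $C=B^3\times[-1,1]$, with projection $\pi\colon C\to B^3$. The last coordinate is the \emph{height}. A \emph{box} is a copy of $C$ embedded by an orientation-preserving similarity. A \emph{column} is the preimage under $\pi$ of a round ball.

\begin{itemize}
\item The colours of $\cL$ are oriented links in $\partial C$ that avoid the corners. A point of $\cL(L_1,\dots,L_k;L)$ consists of $k$ disjoint boxes inside $C$ and a compact oriented surface in their complement, running from the $L_i$ on the boxes to $L$, and radial near its boundary. Identities are adjoined as limits of radial annuli.
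\item The suboperad $\cP$ has as colours the links in $S^2\times(-1,1)$. Its boxes are unrotated and centred at height $0$, and no part of the surface lies above or below a box. So an operation is a surface in $(B^3\setminus\text{balls})\times(-1,1)$.
\item A point of $B^3$ is \emph{ordinary} for a surface if near it the projection is empty, is a single embedded sheet, or consists of two transverse sheets. The suboperad $\cI\subset\cP$ has as colours the \emph{diagrams}, that is, the links with generic projection to $S^2$. Its operations are those for which every point is ordinary.
\item The category $\Lambda$ consists of the unary operations of $\cP$ with a concentric box. It is equivalent to the whole unary part of $\cP$, and to $\Links(S^2\times(-1,1))$.
\end{itemize}

Every colour of $\cL$ is isotopic to a diagram. Forgetting the surface is a fibration, by isotopy extension. Since oriented embeddings of balls retract onto similarities, using boxes loses nothing.

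A \emph{module} is a functor $\Lambda\to\cV$. Stacking in the height direction gives a product $*$ on $\Lambda$. Let $A(L)$ be the space of surfaces in $C$ with boundary $L$. We use the same letter for its chains, so that $A$ is the initial $\cP$-algebra.

\begin{lem}\label{lem:glue}
\begin{enumerate}
\item Cut a $4$-manifold along a bicollared hypersurface $Y$ that misses the prescribed boundary links. The space of surfaces in it is the coend over $\Links(Y)$ of the spaces of surfaces in the cut manifold, naturally in the boundary links.
\item The module $A$ is the left Kan extension of its restriction to the full subcategory of unlinks in $\Lambda$.
\end{enumerate}
\end{lem}

The proof is in \S\ref{sec:cutting}. The empty link counts as an unlink throughout.

\subsection{The state sum}\label{sec:statesum}

The foam evaluation of Robert and Wagner \cite{RW} assigns to a closed $\gl_N$ web $\Gamma\subset S^2$ a finitely generated free graded $R$-module $Z(\Gamma)$. It is the span of the foams in $B^3$ bounded by $\Gamma$, modulo the radical of the evaluation pairing. Put $K=\mathbb Q(x_1,\dots,x_N)$, with $e_i$ the elementary symmetric polynomials. We use the following standard facts; see \cite{RW} and \cite[\S2]{ETW}.

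\begin{itemize}
\item[(Z1)] A foam in $B^3\setminus\text{balls}$ induces a multilinear map, which is unchanged by orientation-preserving diffeomorphisms fixing the boundary. Disjoint union gives $Z(\Gamma)\otimes Z(\Gamma')\cong Z(\Gamma\sqcup\Gamma')$.
\item[(Z2)] The circle has module $R[X]/\prod_i(X-x_i)$, where $X$ is a dot. Let $p_1,\dots,p_N$ be its primitive idempotents over $K$. A sphere decorated by $p_i$ has value $\epsilon_i=\prod_{j\ne i}(x_i-x_j)^{-1}$, and a neck equals $\sum_i\epsilon_i^{-1}p_i\otimes p_i$. So a handle acts as $\sum_i\epsilon_i^{-1}p_i$. The $\epsilon_i$ are distinct, and hence each $p_i$ is a polynomial over $K$ in the handle.
\item[(Z3)] If $\Gamma$ is a resolution of a diagram, the joint eigenspaces in $Z(\Gamma)\otimes K$ of the dots on its thin edges are one-dimensional. They are indexed by the colourings of $\Gamma$.
\item[(Z4)] If $\Gamma$ is a resolution of a two-crossing Hopf diagram, the lowest $q$-degree of $Z(\Gamma)$ is $\Z$, and it generates $Z(\Gamma)$ under $R$ and the dots. The zip and unzip maps between these resolutions are nonzero. (Use the digon relation, and the fact that a zip followed by an unzip is a difference of dots.)
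\end{itemize}

A positive crossing is assigned the zip complex from its oriented smoothing, in degree $0$, to its thick edge, in degree $-1$. A negative crossing is assigned the dual unzip complex, in degrees $1$ and $0$. We use the $q$-shifts that give invariance under all three Reidemeister moves. Tensoring over the crossings of a diagram $D$, with Koszul signs, and applying $Z$ gives the complex $F(D)$.

An operation of $\cI$ acts as follows. Remove a tube around each double curve of the projection. Along an arc insert the identity of the crossing complex, read as an identity, an evaluation or a coevaluation according to where the ends lie. Along a circle insert its trace, which is $(\text{smoothing})\times S^1$ minus $(\text{thick edge})\times S^1$. The resulting sum of foams is a chain map, because a zip slides along a tube. These maps compose strictly, by the zigzag identities and the definition of the trace. Thus $F$ is a strict algebra over $\pi_0\cI$.

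Our one input about functoriality is the main theorem of \cite{ETW}, which holds integrally (see its introduction, and \cite[\S2]{MWW3}). It assigns cup, cap and saddle foams to Morse moves, and local homotopy equivalences to Reidemeister moves, in such a way that isotopic movies of tangles in a disc give homotopic chain maps.

\begin{lem}\label{lem:classes}
There are isotopy invariant classes $[\Sigma]\in H_0F(D)$, for $\Sigma\in A(D)$, which are compatible with the operations of $\cI$. Together with those operations they give the cobordism maps of \cite{ETW}, up to conjugation by a sign on each diagram.
\end{lem}

\begin{proof}
The non-ordinary points of a generic $\Sigma$ are triple points and branch points. There are two oriented kinds of each. Each is bounded by an unlink diagram with no nontrivial symmetry, and the lowest $q$-degree of the homology of this diagram is $\Z$. Choose a generator for each of the four kinds. Define $[\Sigma]$ by removing columns around these points and feeding the generators into the remaining $\cI$-operation. This is compatible with $\cI$ and invariant under ambient isotopies of $B^3$.

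Remove a point of $S^2\setminus D$ and regard $\Sigma$ as a movie from $\emptyset$ to $D$. The state sum is a composite of local maps, one for each move. On Morse moves it agrees with \cite{ETW}. For a Reidemeister move $T\to T'$, duality identifies the complex of maps with $F(T'\cup\overline T)$, as in \cite[Proposition 3.1]{CMW}. The Reidemeister equivalence generates the lowest degree of its homology. So does the state sum: for R1 and R3 by definition, and for R2 because it is the identity of a crossing complex. The two maps therefore differ by a sign depending only on the type of the move.

Both constructions are invariant under ambient isotopies of $3$-space. Twisting a double arc about itself shows that all R2 moves that create crossings have the same sign $\eta$. Straightening a zigzag shows that their inverses do too. Conjugate the functor of \cite{ETW} by $\eta^{n_-}$, where $n_-$ counts negative crossings, so that $\eta=1$. Rotating a triple point or a branch point changes its Reidemeister type at the cost of R2 and Morse moves only. So the sign is constant on each of the four kinds, and we absorb it into the chosen generator. Now the two constructions agree, and $[\Sigma]$ is isotopy invariant.
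\end{proof}

\subsection{All the higher movie moves}

Let $\cI^u\subset\cI$ be the full suboperad on diagrams of unlinks. Call a round ball in $B^3$ \emph{good} for $\Sigma$ if its boundary consists of ordinary points, is transverse to the sheets and double curves, and carries a diagram of an unlink.

\begin{prop}\label{prop:local}
The $\cI$-algebra $A$ is induced from its restriction to $\cI^u$. Restriction is an equivalence from $\Alg_\cP$ to the category of $\cI$-algebras under $A$.
\end{prop}

\begin{proof}
Let $A'$ be induced from $A|_{\cI^u}$. We claim that
\[
A'\sqcup T_\cI V\longrightarrow T_\cP V
\]
is an equivalence for every collection $V$ of complexes indexed by diagrams. The case $V=0$ is the first assertion. The second then follows, since both categories are monadic over such collections.

By the formula for operadic Kan extensions, we must compare $\cP(D_1,\dots,D_k;D)$ with the coend of
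\[
\cI(D_1,\dots,D_k,U_1,\dots,U_m;D)\times A(U_1)\times\dots\times A(U_m)
\]
over tuples of unlink diagrams and $\cI$-operations between them. Fix the $k$ input boxes. Call a finite union of disjoint good balls an admissible cut for $\Sigma$ if its interior contains all the non-ordinary points. A simplex of the bar construction for the coend is a surface with a nested sequence of admissible cuts.

By Lemma \ref{lem:tame}, a family of surfaces can be perturbed so that each member has finitely many non-ordinary points, each the centre of arbitrarily small good balls. For such a surface, any finitely many admissible cuts contain a common smaller one. Lemma \ref{lem:cut} now proves the claim.
\end{proof}

\begin{cor}\label{cor:P}
The space of extensions of $F$ to a $\cP$-algebra in which each $\Sigma$ represents $[\Sigma]$ is contractible.
\end{cor}

\begin{proof}
Extensions are maps $A\to F$ of $\cI$-algebras, or equivalently of $\cI^u$-algebras. On unlinks, $F$ has homology only in degree $0$. So these maps form a discrete set, namely the set of ordinary algebra maps $H_0A\to H_0F$ over $\pi_0\cI^u$. Lemma \ref{lem:classes} specifies one element of it.
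\end{proof}

From now on $F$ denotes this $\cP$-algebra.

\subsection{Flat shapes}

We want to evaluate an arbitrary algebra on planar webs. We do so by writing a thick edge as the cone of a half-twisted band.

Fix a disc $\beta\subset C$ with a single branch point, bounded by the diagram with one negative crossing. Its class is, up to sign, the pair of discs bounding the oriented smoothing. Let $\cD$ be the operad whose operations are those of $\cI$ with finitely many additional, unordered boxes filled by $\beta$. These \emph{$\beta$-boxes} may be rotated by $SO(3)$. We have maps $\cI\to\cD\to\cP$.

A $\cD$-algebra is an $\cI$-algebra under $E$, the free $\cI$-algebra on the $SO(3)$-family of copies of $\beta$. Maps $E\to F$ form a discrete set and are determined by the class of $\beta$. So the $\cD$-algebra $F$ is the strict one in which a $\beta$-box is filled with that signed pair of discs.

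Let $D_c$ be the oriented smoothing of a diagram $D$ at a crossing $c$. One $\beta$-box near $c$ gives an operation $D\to D_c$ if $c$ is positive, and $D_c\to D$ if $c$ is negative. These operations have disjoint supports, so they form a cube. Given a $\cD$-algebra or a module $X$, apply $X$ to the cube, take cofibres in the directions of positive crossings, and take fibres in the directions of negative ones. Call the result $X(W_D)$.

We call the symbol $W=W_D$ a \emph{flat shape}, and write $\gen W$ for the module corepresenting $X\mapsto X(W)$. Three properties follow directly.

\begin{itemize}
\item[(W1)] $X(D)$ has a natural finite filtration whose quotients are shifts of the $X(W_{D'})$, with $D'$ a partial oriented smoothing of $D$. So flat shapes detect equivalences.
\item[(W2)] $F(W_D)$ is $Z(\Gamma)$ in degree $0$, where $\Gamma$ has a thick edge at every crossing of $D$. For $F$, the filtration in (W1) is the cube of resolutions.
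\item[(W3)] In $\Lambda$, unlinks and stacks of flat shapes are isomorphic to flat shapes. For a stack, shrink the layers into disjoint discs of $S^2$, carrying the bands along.
\end{itemize}

Call $X$ \emph{connective} if no $X(W)$ has homology in negative degrees, and \emph{discrete} if every $X(W)$ has homology only in degree $0$.

\begin{lem}\label{lem:D}
A free $\cD$-algebra on degree $0$ generators of flat shape is connective.
\end{lem}

\begin{proof}
Its value on $W_D$ is a sum of homotopy orbits of complexes $\cD(W_{D_1},\dots,W_{D_k};W_D)$. Each of these is formed from a cube of spaces of operations, with one direction for each crossing of $D,D_1,\dots,D_k$.

Orient double curves so that they leave a ball at the positive crossings on its boundary. Every double arc then begins at a \emph{source}, meaning a positive input crossing or a negative output crossing. It ends at a $\beta$-box or at one of the other boundary crossings, which we call \emph{sinks}. Unwinding the variances, we take
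\begin{align*}
&\operatorname{cofibre}(\text{present}\to\text{smoothed})&&\text{at a sink,}\\
&\operatorname{fibre}(\text{smoothed}\to\text{present})&&\text{at a source.}
\end{align*}

The map at a source is a weak equivalence onto the components in which the arc from that source ends at a $\beta$-box. Indeed, since that box may rotate, the space of identifications of a neighbourhood of the arc and the box with the standard model is contractible. Retracting the box along the arc gives the inverse.

Let $s$ be the number of sources. Filter by the set of sinks that are present, and consider a quotient in which $t$ sinks are present. The cube in the source directions is the cube of intersections of $s$ unions of components of a single space. So the quotient is $C_*(Y)[t-s]$, where $Y$ is the space of operations in which all sources are present and no arc ends at a $\beta$-box. In such an operation the arcs match the sources with the sinks. Hence $Y$ is empty unless $t=s$.
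\end{proof}

Call a module \emph{$n$-cellular} if it is built from the modules $\gen W[n]$ by colimits and extensions. Call a $\cP$-algebra \emph{cellular} if it is built from the algebras $T_\cP\gen W$ by colimits. Write $F[V]$ for the coproduct $F\sqcup T_\cP V$ of $\cP$-algebras.

\begin{prop}\label{prop:F}
\begin{enumerate}
\item If $V$ is $0$-cellular, then $F[V]$ is connective. If a map $V\to V'$ of $0$-cellular modules has $n$-cellular cofibre, then the cofibre of $F[V](W)\to F[V'](W)$ has no homology below degree $n$.
\item The $\cP$-algebra $F$ is cellular.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Proposition \ref{prop:local}, algebras under $F$ are the same for $\cI$, $\cD$ and $\cP$. If $V$ is a finite sum of modules $\gen W$, then $F[V]$ is thus a coproduct of connective $\cD$-algebras. It is connective by Lemmas \ref{lem:D} and \ref{lem:formal}. In general $F[V]=\bigoplus_m\Phi_m(V,\dots,V)_{h\Sigma_m}$, where $\Phi_m$ preserves colimits in each variable. The case just treated shows that $\Phi_m(\gen{W_1},\dots,\gen{W_m})$ is connective. Both assertions follow.

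(2) Form pushouts in $\cI$-algebras. Induction to $\cP$ is $A\sqcup-$ from $\cI$, and $A\sqcup_E-$ from $\cD$. The $\cD$-algebra $F$ is connective, so $A\sqcup_EF$ is cellular by Lemma \ref{lem:formal}.

The $\cI$-algebra $E$ is built by colimits from free algebras on unlink diagrams. So is $A$, by Proposition \ref{prop:local} and Lemma \ref{lem:formal}. By (W3), $A\sqcup E$ and $A\sqcup A$ are cellular. Hence so are
\[
A\sqcup_EA=(A\sqcup A)\sqcup_{A\sqcup E}A
\quad\text{and}\quad
F=(A\sqcup_EF)\sqcup_{A\sqcup_EA}A.\qedhere
\]
\end{proof}

\section{Removing the projection}\label{sec:four}

Three things can happen in $\cL$ but not in $\cP$. A sheet can pass over or under an input, an input can rotate, and one input can pass over another. The first needs a calculation, which we do now.

\subsection{Sweeping a sheet past an input}

Let $O\subset S^2$ be the equator. The northern and southern hemispheres give morphisms $h_+,h_-\colon\emptyset\to O$ in $\Lambda$. The next lemma plays the role of the sweep-around move of \cite{MWW}.

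\begin{lem}\label{lem:sweep}
For every flat shape $W$, the two maps $h_\pm*\id\colon H_0F(W)\to H_0F(O*W)$ agree. The same holds for $\id*h_\pm$.
\end{lem}

\begin{proof}
The two statements have the same proof, and we give the first. The modules are free, so we may extend scalars to $K$. Write $H$ for the homology of $F\otimes_RK$.

Let $S_i\colon\emptyset\to\emptyset$ be the concentric sphere decorated by $p_i$. By (Z2) it is a linear combination of morphisms of $\Lambda$. So $s_i=\epsilon_i^{-1}S_i*\id$ is a natural endomorphism of the module $F\otimes K$. It acts on $H(W)$, and commutes there with handles on thin edges, hence with dots.

Move $W$ close to the north pole. Then $H(O*W)=H(O)\otimes H(W)$ and $h_-*\id=1\otimes\id$. Capping off with decorated southern hemispheres gives $h_+*\id=\sum_ip_i\otimes s_i$. We must therefore show that $s_i=1$.

\emph{Unlinks.} Their homology is spanned by the classes of discs with handles. Once the input is filled by such a surface, the sphere above it can be shrunk into an empty column. So $s_i=1$.

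\emph{Split unions.} Consider the binary operation giving $H(L)\otimes H(L')\cong H(L\sqcup L')$. A sphere enclosing both inputs is isotopic to two spheres, one around each input, joined by a neck with nothing below it. Cutting the neck shows that $s_i$ acts as $s_i\otimes s_i$.

\emph{Hopf links.} Let $W$ be one of the four flat shapes in the cube of a Hopf diagram, and let $g$ be the generator from (Z4). The element $(h_+*\id)g$ has the same degree as $1\otimes g$, so it is an integer multiple of it. By (Z4), $s_i$ acts on all of $H(W)$ by that integer. The edge maps of the cube are nonzero and commute with $s_i$, so the four integers agree. One of the shapes is an unlink, so they equal $1$. By (W1) and (W2), the homology of the Hopf link is the homology of this cube, compatibly with $s_i$. Hence $s_i=1$ for both Hopf links.

\emph{All links.} If $L'$ differs from $L$ by a crossing change, two merging bands give a cobordism $b$ from $L\sqcup(\text{Hopf link})$ to $L'$. Let $\overline b$ be its reverse. Then $b\circ\overline b$ is the identity of $L'$ with two tubes attached, each having both feet on one component. Make the tubes thin and generic, so that each has a neck alone in some column. Cutting the necks shows that each tube acts as $\sum_j\epsilon_j^{-1}p_j$, which is invertible. So $b$ is surjective on $H$. Induction on the number of crossing changes from an unlink gives $s_i=1$ on $H(L)$ for every $L$.

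\emph{Flat shapes.} The map $s_i-1$ vanishes on the homology of each vertex of the cube defining $W$. So it is nilpotent on $H(W)$. It also preserves the one-dimensional eigenspaces of (Z3), and hence it is zero.
\end{proof}

\subsection{Free lasagna algebras}

\begin{prop}\label{prop:free}
Let $V$ be a finite sum of modules $\gen W$. As a $\cP$-algebra, $T_\cL V$ has an exhaustive increasing filtration, starting in degree $0$, with the following properties.
\begin{enumerate}
\item The associated graded algebra is $T_\cP(\bigoplus_{k\ge1}Q_k)$, for modules $Q_k$ in filtration degree $k-1$.
\item The module $Q_k$ is $3(k-1)$-cellular.
\item The natural map $V\to Q_1$ has $1$-cellular cofibre, and $\Map(Q_1,F)\to\Map(V,F)$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
We have
\[
T_\cL V(L)=\bigoplus_{k\ge0}\big(C_*\cL(-,\dots,-;L)\otimes_{\Lambda^k}V^{\boxtimes k}\big)_{h\Sigma_k}.
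\]
The \emph{shadow} of a box is the projection of its centre. Let $\delta$ be the number of input boxes minus the number of distinct shadows. It is unchanged by the action of $\Lambda$ on the inputs, and it adds when operations are inserted into an operation of $\cP$. So the open sets $\{\delta\le p\}$ filter $T_\cL V$ as a $\cP$-algebra.

Let $Q_k$ be the top quotient of the $k$th summand. It is formed from chains relative to the subspace where the $k$ shadows are not all equal. Since $Q_k$ is a summand of the associated graded, we obtain a map $T_\cP(\bigoplus Q_k)\to\operatorname{gr}T_\cL V$.

(1) Before taking orbits, each arity of this map preserves colimits in each input module. So we may fix input links. Let $\lambda$ be a partition of the $k$ inputs into $m$ blocks. Let $\cL_\lambda$ be the open set of operations in which boxes from different blocks have different shadows. Let $\Delta_\lambda\subset\cL_\lambda$ be the closed subset where each block has a single shadow. By excision, the quotient in filtration degree $k-m$ is
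\[
\bigoplus_\lambda C_*(\cL_\lambda,\cL_\lambda\setminus\Delta_\lambda).
\]

Let $\cL'_\lambda$ be the space of operations together with $m$ disjoint columns, each containing the boxes of one block in its interior. Let $\Delta'_\lambda$ be the preimage of $\Delta_\lambda$. Cut along the sides of the columns and rescale their heights. Lemma \ref{lem:glue}(1) then identifies $C_*(\cL'_\lambda,\cL'_\lambda\setminus\Delta'_\lambda)$ with the $\lambda$-summand of the free $\cP$-algebra. Our map forgets the columns.

This map is the pullback, along a fibration, of a submersion between manifolds of configurations. The sets $\Delta'_\lambda$ and $\Delta_\lambda$ lie over submanifolds of codimension $3(k-m)$. The submersion identifies their normal bundles. It is also a homotopy equivalence between them, since both are equivalent to the corresponding space of centres and frames. The Thom isomorphism proves (1).

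(2) Let $B_k$ be the space of $k$ distinct framed points of $\R^4$, modulo translations and dilations. It is connected. The map from operations to $B_k$ is invariant under the actions of $\Lambda$ on the inputs and on the output. It is a fibration followed by a submersion with contractible fibres. So its homotopy fibres form a local system of $\Lambda$-multimodules on $B_k$.

Before taking orbits, $Q_k$ is the complex of chains with coefficients in this local system, applied to $V$, relative to the complement of a closed submanifold of codimension $3(k-1)$. This pair has a CW model with no relative cells of lower dimension. It therefore suffices to show that one fibre, applied to $\gen{W_1},\dots,\gen{W_k}$, is $0$-cellular.

Take the fibre where the boxes are unrotated and lie in order along the vertical axis. Their complement is a shell $S^2\times I\times[-1,1]$ together with $k+1$ plugs $B^3\times I$, lying above, between and below the boxes. Cut off the plugs. By Lemma \ref{lem:glue}, the resulting module is the coend
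\begin{equation}\label{eq:plugs}
\int^{U_0,\dots,U_k}\gen{U_0*W_1*U_1*\dots*W_k*U_k}\otimes A(U_0)\otimes\dots\otimes A(U_k),
\end{equation}
where the $U_j$ range over unlinks. Each $A(U_j)$ is the chain complex of a space. So this module is $0$-cellular, by (W3).

(3) Here $B_1=SO(4)$. Let $V=\gen W$, and let $M$ be the module \eqref{eq:plugs} for $k=1$. Let $X$ be any module having no homology of positive degree on flat shapes. By \eqref{eq:plugs}, $\Map(M,X)$ is a discrete set. It consists of the natural families of maps
\[
\pi_0A(U_0)\times\pi_0A(U_1)\longrightarrow H_0X(U_0*W*U_1).
\]
The set $\Map(Q_1,X)$ is its subset of $\pi_1SO(4)$-invariants.

A generic surface in $C$ misses the vertical axis, and so is a morphism from $\emptyset$ in $\Lambda$. A natural family is therefore determined by its value $v\in H_0X(W)$ on the empty surfaces, through the formula
\begin{equation}\label{eq:family}
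(\Sigma_0,\Sigma_1)\longmapsto(\Sigma_0*\id*\Sigma_1)\,v.
\end{equation}
Thus $\Map(Q_1,X)\to\Map(V,X)$ is an injection of sets, and the space of maps from the cofibre of $V\to Q_1$ to $X$ is contractible. The $0$-cellular modules are the nonnegative part of a $t$-structure \cite[Proposition 1.4.4.11]{HA}, and these $X$ are its nonpositive part. So the cofibre is $1$-cellular.

Now let $X=F$. We must show that every $v$ occurs. A generic isotopy of $\Sigma_0$ or $\Sigma_1$ crosses the axis finitely many times. Each crossing replaces $\Theta\circ h_+$ by $\Theta\circ h_-$, or the reverse, for some morphism $\Theta$. By Lemma \ref{lem:sweep} and (W3), formula \eqref{eq:family} is well defined, and it is then natural. So $\Map(M,F)=\Map(V,F)$.

Finally, the generator of $\pi_1SO(4)$ comes from $SO(3)$. It acts on $v$ by the trace of a full rotation of $S^2$. That trace lies in $\cD$, where $F$ is strict, and it acts as the identity by (Z1).
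\end{proof}

\subsection{Proofs of the theorems}

Write $\Ind$ for induction from $\cP$ to $\cL$. All coproducts below are coproducts of $\cP$-algebras.

\begin{prop}\label{prop:ind}
Let $Y$ be a cellular $\cP$-algebra.
\begin{enumerate}
\item Both $F\sqcup Y$ and $F\sqcup\Ind Y$ are connective.
\item The map $F\sqcup Y\to F\sqcup\Ind Y$ is surjective on $H_0$ of each flat shape.
\item The map $\Map_\cP(\Ind Y,F)\to\Map_\cP(Y,F)$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
The class of $Y$ with all three properties is closed under sifted colimits. The algebras $T_\cP V$, with $V$ as in Proposition \ref{prop:free}, are closed under finite coproducts. So they generate all cellular algebras under sifted colimits, and we may take $Y=T_\cP V$ and $\Ind Y=T_\cL V$.

Place $F$ in filtration degree $0$. Passing to the associated graded is symmetric monoidal and preserves colimits, so it commutes with coproducts of algebras. Thus $F\sqcup T_\cL V$ is filtered with associated graded $F[\bigoplus Q_k]$. By Propositions \ref{prop:F}(1) and \ref{prop:free}(2), this is connective, and its parts of positive filtration degree have no homology below degree $3$. This proves (1). It also shows that $F[Q_1]\to F\sqcup T_\cL V$ is an isomorphism on $H_0$.

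Propositions \ref{prop:F}(1) and \ref{prop:free}(3) now give (2). For (3), apply Lemma \ref{lem:formal} to algebras under $F$. Since $F$ is discrete, we obtain
\[
\Map_\cP(T_\cL V,F)\simeq\Map(Q_1,F)\simeq\Map(V,F).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:lasagna} and \ref{thm:unique}]
Put $J=\Ind F$. Proposition \ref{prop:ind} applies to $F$, by Proposition \ref{prop:F}(2).

The free $\cL$-algebra under $J$ on a finite sum $V$ of modules $\gen W$ is $\Ind(F[V])$. It receives a map from $F$, so it is a retract of $F\sqcup\Ind(F[V])$. Hence it is connective. In particular $J$ is connective, and Lemma \ref{lem:formal} applies to $\cL$-algebras under $J$. Define $\CKh$ to be the truncation $\tau J$.

By Proposition \ref{prop:ind}(3), the unit $F\to J$ has a retraction. So it is injective on $H_0$ of flat shapes. The composite $F\sqcup F\to F\sqcup J\to J$ is surjective on $H_0$, by Proposition \ref{prop:ind}(2), and it factors through the unit. So the unit is an isomorphism on $H_0$. Both $F$ and $\tau J$ are discrete, and (W1) shows that $F\to\tau J$ is an equivalence of $\cP$-algebras. This proves Theorem \ref{thm:lasagna}.

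By Corollary \ref{cor:P}, the space in Theorem \ref{thm:unique} is the space of $\cL$-algebras $G$ with an equivalence of $\cP$-algebras $F\to G$. These are the algebras under $J$ for which $F\to G$ is an equivalence. Each is discrete, so the space of maps $\tau J\to G$ under $J$ is contractible. Every such map is an equivalence. This proves Theorem \ref{thm:unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:functor}]
The unary operations of $\cL$ with a concentric unrotated box form a model of $\Links(S^3)$. Restricting $\CKh$ gives the functor.

Next take links in the top face of $C$. Consider the operations whose boxes are unrotated and centred at height $0$, with no surface below any box. They form an operad over the little $3$-balls operad. The complement of the boxes and of the regions below them is a copy of $B^3\times I$. So the fibre over a configuration is the space of cobordisms from the union of the input links to the output link. This is the operad underlying the $E_3$-monoidal category $\Links(\R^3)$, and restricting $\CKh$ to it gives a lax $E_3$-monoidal functor.

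Slide the links to the side of $C$. The structure maps become the disjoint union operations of $\cI$, which are equivalences by (Z1). So the functor is $E_3$-monoidal. A cobordism becomes an operation of $\cP$, and Lemma \ref{lem:classes} identifies its homotopy class with that of \cite{ETW}.
\end{proof}

\section{Loose ends}\label{sec:remarks}

\subsection{Recovering the lasagna algebra on homology}
The links of \cite{MWW,Wed} are framed. Their complexes differ from ours by the mirror convention and by a $q$-shift proportional to the self-linking number. That number is additive over framed lasagna diagrams. So pulling $\CKh$ back to framed links and shifting gives the framed form of Theorems \ref{thm:functor} and \ref{thm:lasagna}. Its homology is the lasagna algebra of \cite{MWW,MWW3}, which is determined by cobordisms in $\R^3\times I$ and by disjoint union. We did not use their sweep-around theorem.

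\subsection{Families of surfaces}
Let $\cS$ be the space of cobordisms from $L$ to $L'$ in $S^3\times I$. A class in $H_k(\cS)$ now gives a map from the homology of $L$ to that of $L'$ which shifts homological degree by $k$. These maps respect composition. The usual cobordism maps are the case $k=0$.

\subsection{What is not treated}
All our links are coloured by the vector representation. We say nothing about other colours, odd Khovanov homology or Khovanov spectra. Theorem \ref{thm:lasagna} supplies the input assumed in \cite{MWW2} for a chain-level invariant of $4$-manifolds, but we have not studied that invariant.

\appendix
\section{Technical details}

\subsection{Generic families}

\begin{lem}\label{lem:tame}
Let $Y$ be $B^3$ with some open balls removed, and let $p_0$ be an interior point. Consider a family of surfaces in $Y\times(-1,1)$, parametrised by an $n$-disc, with fixed boundary diagrams. It can be approximated by a family in which every member has finitely many non-ordinary points, and in which those points and $p_0$ are centres of arbitrarily small good balls.
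\end{lem}

\begin{proof}
Parametrise the family by embeddings of one surface, itself analytically embedded in some Euclidean space. All points in a thin collar of $\partial Y$ are ordinary, and they stay so under small perturbations. Approximate the embeddings by ones that are real analytic away from a still thinner collar. Then add a small polynomial map of high degree, cut off in that collar. By Sard's theorem, we may assume that outside the collar the family is transverse to any prescribed finite list of multijet strata. We use standard properties of semianalytic sets \cite{BM}.

Outside the collar, a member $\Sigma$ meets each vertical line in a compact analytic subset, hence in a finite set. A non-ordinary point is the image of a singular point of $\pi|_\Sigma$, of a pair of tangent sheets, or of a triple of points. Call such a configuration \emph{degenerate} if it is a tangent pair, or if it is not cut out transversally. Degeneracy has codimension at least $3$ for a point, $5$ for a pair and $7$ for a triple. These exceed the dimensions $2$, $4$ and $6$ of the sources. So we may assume that no member has $n+1$ degenerate configurations with distinct images. The other configurations are isolated points of relatively compact semianalytic sets, so they are finite in number. Hence $\Sigma$ has finitely many non-ordinary points.

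Fix $p$ outside the collar. By the curve selection lemma, small spheres about $p$ are transverse to the sheets and double curves. The link over such a sphere is split by height into one piece for each point $x=(p,z_0)$ of $\Sigma$. It remains to see that each piece is an unknot.

Put $\rho=|\pi-p|^2$ and $w=(z-z_0)^2$. There is a punctured neighbourhood of $x$ in $\Sigma$ on which no function $\rho+sw$ with $s\in[0,1]$ has a critical point. Otherwise curve selection would give an arc of such critical points starting at $x$. That is impossible, because near the start of the arc $\rho$ has positive derivative and $w$ has nonnegative derivative. So for small $c$ the curves $\Sigma\cap\{\rho+sw=c\}$ near $x$ vary by an isotopy. At $s=0$ we have our piece. At $s=1$ we have the link of a smooth point in a round sphere, which is an unknot.
\end{proof}

\subsection{Cutting}\label{sec:cutting}

Let $\cS$ be a space of surfaces. Suppose we are given a space of \emph{cuts} with an open transitive relation $<$, and an open set of \emph{admissible} pairs $(\Sigma,c)$. Let $X_p$ be the space of surfaces with admissible cuts $c_0<\dots<c_p$.

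\begin{lem}\label{lem:cut}
Suppose that every family over a disc can be approximated by one in which, for each member, every finite set of admissible cuts has an admissible lower bound. Then $|X_\bullet|\to\cS$ is a weak equivalence.
\end{lem}

\begin{proof}
First give the cuts the discrete topology, obtaining $X^\delta_\bullet$. Take a family over a disc, with a lift on the boundary. After we discard small barycentric coordinates, the lift survives small perturbations of the family. So we may assume that the family is as in the hypothesis. The pullback of $|X^\delta_\bullet|$ to the disc is a Serre microfibration \cite[Proposition 2.8]{GRW}. Its fibres are weakly contractible, since a lower bound cones off any finite subcomplex. It is therefore a trivial Serre fibration \cite[Lemma 2.2]{Wei}, and the lift extends. Thus $|X^\delta_\bullet|\simeq\cS$.

Now let $X_{p,q}$ consist of surfaces with $p+1$ discrete cuts below $q+1$ continuously varying ones. The same argument, with $X_q$ in place of $\cS$, shows that $|X_{\bullet,\bullet}|\to|X_\bullet|$ is a weak equivalence. Linear interpolation makes it homotopic over $\cS$ to a map that factors through $|X^\delta_\bullet|$. So $|X_\bullet|$ is a homotopy retract of $|X^\delta_\bullet|$ over $\cS$.
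\end{proof}

In our applications $X_\bullet$ models a bar construction, with two standard modifications. Surfaces are only transverse to the cuts, rather than cylindrical near them; straightening them is a contractible choice. Also, the links on the cuts vary continuously, rather than in a discrete set of colours. Restriction to these links is a fibration, and their isotopies are invertible morphisms, so the two descriptions present the same $\infty$-category and the same coend. Compare \cite[\S5]{ERW}.

\begin{proof}[Proof of Lemma \ref{lem:glue}]
For (1), the cuts are the levels of an open bicollar, and a level is admissible if it is transverse to the surface. Sard's theorem provides lower bounds. For (2), we may assume that the boundary link is a diagram. The cuts are concentric balls, and the admissible ones are the good ones. Lemma \ref{lem:tame} provides lower bounds. It does so equally if we admit all transverse concentric balls that carry an unlink, and this gives the required coend.
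\end{proof}

\subsection{Truncating algebras}

\begin{lem}\label{lem:formal}
Let $\mathcal A$ be the category of algebras over $\cD$, $\cP$ or $\cL$, possibly under a fixed algebra. Suppose that its free objects on finitely many degree $0$ generators of flat shape are connective.
\begin{enumerate}
\item The connective objects are closed under colimits, and are generated from these free objects by sifted colimits.
\item Each connective $X$ has a map to a discrete object $\tau X$ which is an isomorphism on $H_0$ of flat shapes. For discrete $Y$, it gives $\Map(\tau X,Y)\simeq\Map(X,Y)$.
\end{enumerate}
The same holds for $\cI^u$-algebras, with colours in place of flat shapes.
\end{lem}

\begin{proof}
Let $\mathcal T$ be the full subcategory of these free objects, with all $q$-shifts. It is closed under finite coproducts. So there is a colimit-preserving functor $P_\Sigma(\mathcal T)\to\mathcal A$ from its category of product-preserving presheaves \cite[\S5.5.8]{HTT}.

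Evaluation on $W$ preserves sifted colimits, so the image consists of connective objects. The space of maps from a free object to $X$ is a product of spaces $\Omega^\infty X(W)$. On connective objects this commutes with sifted colimits, so the functor is fully faithful. Its counit replaces each $X(W)$ by its connective cover. By (W1), the image therefore consists of all the connective objects. This proves (1). For (2), take $\tau$ to be $0$-truncation in $P_\Sigma(\mathcal T)$, which is computed by applying $\pi_0$ objectwise.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).
\bibitem{BM} E.~Bierstone, P.~Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).
\bibitem{Bla} C.~Blanchet, \emph{An oriented model for Khovanov homology}, J. Knot Theory Ramifications 19 (2010).
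\bibitem{Bon} M.~Bondarko, \emph{Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes}, J. K-Theory 6 (2010).
\bibitem{Cap} C.~Caprau, \emph{$sl(2)$ tangle homology with a parameter and singular cobordisms}, Algebr. Geom. Topol. 8 (2008).
\bibitem{CMW} D.~Clark, S.~Morrison, K.~Walker, \emph{Fixing the functoriality of Khovanov homology}, Geom. Topol. 13 (2009), 1499--1582.
\bibitem{ERW} J.~Ebert, O.~Randal-Williams, \emph{Semisimplicial spaces}, Algebr. Geom. Topol. 19 (2019).
\bibitem{ETW} M.~Ehrig, D.~Tubbenhauer, P.~Wedrich, \emph{Functoriality of colored link homologies}, Proc. Lond. Math. Soc. 117 (2018); arXiv:1703.06691.
\bibitem{GRW} S.~Galatius, O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018).
\bibitem{Jac} M.~Jacobsson, \emph{An invariant of link cobordisms from Khovanov homology}, Algebr. Geom. Topol. 4 (2004).
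\bibitem{Kho} M.~Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. 101 (2000).
\bibitem{Kho2} M.~Khovanov, \emph{An invariant of tangle cobordisms}, Trans. Amer. Math. Soc. 358 (2006).
\bibitem{KR} M.~Khovanov, L.~Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008).
\bibitem{LMRSW} Y.~L.~Liu, A.~Mazel-Gee, D.~Reutter, C.~Stroppel, P.~Wedrich, \emph{A braided monoidal $(\infty,2)$-category of Soergel bimodules}, arXiv:2401.02956.
\bibitem{HTT} J.~Lurie, \emph{Higher Topos Theory}, Princeton University Press, 2009.
\bibitem{HA} J.~Lurie, \emph{Higher Algebra}, 2017.
\bibitem{MWW2} C.~Manolescu, K.~Walker, P.~Wedrich, \emph{Skein lasagna modules and handle decompositions}, arXiv:2206.04616.
\bibitem{MWW} S.~Morrison, K.~Walker, P.~Wedrich, \emph{Invariants of $4$-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022); arXiv:1907.12194.
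\bibitem{MWW3} K.~Morrison, K.~Walker, P.~Wedrich, \emph{Invariants of surfaces in smooth $4$-manifolds from link homology}, arXiv:2401.06600.
\bibitem{RW} L.-H.~Robert, E.~Wagner, \emph{A closed formula for the evaluation of $\mathfrak{sl}_N$-foams}, arXiv:1702.04140.
\bibitem{SW} C.~Stroppel, P.~Wedrich, \emph{Braiding on type A Soergel bimodules: semistrictness and naturality}, arXiv:2412.20587.
\bibitem{Wed} P.~Wedrich, \emph{From link homology to topological quantum field theories}, arXiv:2509.08478.
\bibitem{Wei} M.~Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. 7 (2005).
\end{thebibliography}

\end{document}
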